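\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cO}{\mathcal{O}}

\title{Multisecant planes to algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a closed formula for the number of $n$-secant $(n-j-1)$-planes to a smooth projective surface, for all $n$ and $j$ for which finitely many are expected. It is the analogue for surfaces of the formulas of Castelnuovo and Macdonald for curves. The case $j=1$ is Lehn's formula. For $K3$ and abelian surfaces we deduce vanishing and existence statements for every $j$.
\end{abstract}

{\bf Classification}. 14N10 (primary), 14C05, 14J28 (secondary).

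\section{Introduction\label{secintro}}
Let $S$ be a smooth complex projective surface, $H$ a line bundle on $S$, and $W\subset H^0(S,H)$ a subspace of dimension $r+1$. Write $H^{[n]}$ for the tautological bundle of rank $n$ on the Hilbert scheme $S^{[n]}$. For $1\leq j\leq n$, let $V_{n,j}(W)\subset S^{[n]}$ be the scheme where the evaluation map $W\otimes\cO\rightarrow H^{[n]}$ has corank at least $j$. When $W$ embeds $S$ in $\mathbf{P}^r$, its points are the subschemes of length $n$ which lie in an $(n-j-1)$-plane. We are interested in the case where the expected dimension of $V_{n,j}(W)$ is zero, that is,
\begin{equation}\label{eqdim}
jm=2n,\qquad\hbox{where } m:=r+1-n+j .
\end{equation}
By the Porteous formula \cite[Chapter 14]{fulton}, if $V_{n,j}(W)$ is finite, its length is
$$N_{n,j}(S,H):=\int_{S^{[n]}}s_{(m^j)}(H^{[n]}).$$
Here $s_\lambda(H^{[n]})$ is the Schur function $s_\lambda$ of the Chern roots, and $(m^j)$ is the partition with $j$ parts equal to $m$.

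For curves, the corresponding problem was solved by Castelnuovo for $j=1$ and by Macdonald for all $j$. The answer is a coefficient of an explicit symmetric series multiplied by a Vandermonde factor; see \cite[Chapter VIII, \S4]{acgh}. For surfaces, Le Barz \cite{lebarz} found the formulas for multisecant lines and some other small cases, and further individual cases can be reached through multiple point formulas \cite{mr}. The infinite series $j=1$ is that of the top Segre classes. Its generating function was conjectured by Lehn \cite{lehn}, and the conjecture was proved by Marian, Oprea and Pandharipande \cite{mop1,mop2} and Voisin \cite{voisin}. That result has since been extended to the top Segre classes of tautological classes of any rank \cite{mop3,gm,wall}. These extensions give the integral of a power of the total Segre class of $H^{[n]}$, but they do not separate the Schur functions occurring in it. As far as we know, no formula valid for all $n$ was available for any $j\geq2$. We refer to \cite{ung} for a discussion of the problem.

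Our formula involves four symmetric power series in variables $\alpha_1,\ldots,\alpha_j$. Let $e_i$ be the elementary symmetric functions of these variables, and put
$$F(t)=\sum_{i=0}^j(-1)^ie_i\,(t^i+t^{i-2}+\cdots+t^{-i}),\qquad \log F(t)=\sum_{k\in\mathbb{Z}}f_kt^k ,$$
where the logarithm is expanded in powers of the $\alpha_i$. Set $P_i=1+\alpha_i^2+\alpha_ie_1$ and $\Theta=\prod_{i<l}(1-\alpha_i\alpha_l)$, and define
$$P=\prod_{i=1}^jP_i,\qquad A=\Theta\sqrt{F(1)F(-1)},\qquad B=\exp f_0,\qquad
C=\exp\sum_{k\geq1}\Big(f_{2k}-\frac k2f_k^2\Big).$$
Equivalently, $F(t)=B\prod_{i=1}^j(1-\rho_it)(1-\rho_i/t)$ with $\rho_i$ small, and $C=\prod_{i\leq l}(1-\rho_i\rho_l)$.

\begin{theo}\label{theomain} Assume (\ref{eqdim}). Then $(-1)^nN_{n,j}(S,H)$ is the coefficient of the Schur function $s_{(m^j)}(\alpha_1,\ldots,\alpha_j)$ in
\begin{equation}\label{eqmain}
P^{\,r+1-\chi(H)}\;A^{\,2-\chi(\cO_S)}\;B^{\,H\cdot K_S-K_S^2}\;C^{\,K_S^2}.
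\end{equation}
In other words, it is the coefficient of $\alpha_1^{m+j-1}\alpha_2^{m+j-2}\cdots\alpha_j^{m}$ in the product of (\ref{eqmain}) with $\prod_{i<l}(\alpha_i-\alpha_l)$.
\end{theo}

When the multisecant planes move in a family, one imposes Schubert conditions on them. The resulting numbers are combinations of the other Schur numbers of $H^{[n]}$, which we also compute.

\begin{theo}\label{theoschur} Let $\lambda$ be a partition of $2n$ with at most $j$ parts. Then $(-1)^n\int_{S^{[n]}}s_\lambda(H^{[n]})$ is the coefficient of $\prod_i\alpha_i^{\lambda_i+j-i}$ in
$$\prod_{i<l}\frac{\alpha_i-\alpha_l}{1-\alpha_i\alpha_l}\;\prod_iP_i^{\,\lambda_i-i+n-\chi(H)}\;A^{\,2-\chi(\cO_S)}\;B^{\,H\cdot K_S-K_S^2}\;C^{\,K_S^2}.$$
\end{theo}

If $K_S$ is trivial, only the polynomials $P$ and $A^2$ remain in (\ref{eqmain}). This has the following consequences. For $j=1$, the first one is the vanishing on which \cite{mop1} and \cite{voisin} are based.

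\begin{coro}\label{corotriv} Assume (\ref{eqdim}).

(i) Let $S$ be a $K3$ surface with $H^2=2g-2$. Then $(-1)^nN_{n,j}$ is the coefficient of $s_{(m^j)}$ in $P^{r-g}$. It vanishes for $0\leq r-g<m/2$.

(ii) Let $S$ be an abelian surface with $H$ ample and $h^0(H)=r+1$. Then $N_{n,j}=0$ for $n>j^2$, and $N_{j^2,j}=(j+1)^2$. In particular, if $H^2=2j(j+1)$, some subscheme of length $j^2$ imposes at most $j^2-j$ conditions on $|H|$.
\end{coro}

As in the proofs of Lehn's conjecture, we use the universality theorem of Ellingsrud, G\"ottsche and Lehn \cite{egl} to reduce to four unknown series, and we determine these by a vanishing statement. Here the statement is the vanishing of the polar part of a certain sum over monomial ideals. This identity is the rank one case of Nekrasov's equations \cite{nek}; see also \cite{bgg}. We recall it in Section \ref{secloc}. In Section \ref{secsolve} we solve it to second order, following the method used for the loop equations of matrix models \cite{ackm,ce}. The two theorems are deduced in Section \ref{secproof} by Lagrange inversion. Section \ref{secex} discusses enumerativity and gives examples.

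\section{Localization and vanishing of polar parts\label{secloc}}
Let $g(z)$ be holomorphic near a closed disc centered at $0$, with boundary $\Gamma$. All contour integrals are normalized by $1/2\pi i$. If $x_1,\ldots,x_n$ are the Chern roots of $H^{[n]}$, we set
$$G=\sum_{n\geq0}q^n\int_{S^{[n]}}\exp\big(g(x_1)+\cdots+g(x_n)\big).$$
By \cite[Theorem 4.2]{egl}, $\log G$ is a linear combination of $H^2$, $H\cdot K_S$, $K_S^2$ and $c_2(S)$, whose coefficients are power series in $q$ depending only on $g$. These coefficients are determined by the toric pairs $(S,H)$.

Let a two-dimensional torus act on $\mathbb{C}^2$ with cotangent weights $\varepsilon_1,\varepsilon_2$. Put $\varepsilon=\varepsilon_1+\varepsilon_2$ and $\eta=\varepsilon_1\varepsilon_2$, of degrees $1$ and $2$ respectively. The fixed points of the Hilbert schemes of $\mathbb{C}^2$ are indexed by partitions $\lambda$. We identify $\lambda$ with the set of weights $c\in\mathbb{N}\varepsilon_1+\mathbb{N}\varepsilon_2$ of the tautological bundle at the fixed point, and we write $e(T_\lambda)$ for the product of the tangent weights. Define
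$$Z=\sum_\lambda w_\lambda,\qquad w_\lambda=\frac{q^{|\lambda|}}{e(T_\lambda)}\prod_{c\in\lambda}e^{g(c)},\qquad \Phi=\eta\log Z,$$
and write $\langle X\rangle=Z^{-1}\sum_\lambda w_\lambda X_\lambda$ for a function $X$ on partitions. Finally let
\begin{equation}\label{eqY}
Y_\lambda(z)=z\prod_{c\in\lambda}\frac{(z-c-\varepsilon_1)(z-c-\varepsilon_2)}{(z-c)(z-c-\varepsilon)}
=z\prod_{c\in\lambda}\Big(1+\frac{\eta}{(z-c)(z-c-\varepsilon)}\Big).
\end{equation}
We expand such expressions in powers of $q$ and of the $\varepsilon_i$, with $z$ near $\Gamma$. We call a series {\it regular} if all its coefficients extend holomorphically to the disc.

\begin{lemm}[Nekrasov]\label{leloop} The series $\langle Y(z+\varepsilon)\rangle-q\,e^{g(z)}\langle Y(z)^{-1}\rangle$ is regular.
\end{lemm}
\begin{proof} Take $\varepsilon_1,\varepsilon_2$ small and general. The poles of $Y_\lambda(z)^{-1}$ are simple and lie at the boxes which can be added to $\lambda$. Those of $Y_\mu(z+\varepsilon)$ are simple and lie at the boxes which can be removed from $\mu$. It therefore suffices to show that for $\mu=\lambda\cup\{c\}$,
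\begin{equation}\label{eqratio}
e(T_\mu)/e(T_\lambda)=Y_\lambda'(c)\,\Res_{z=c}Y_\mu(z+\varepsilon).
\end{equation}
Put $\kappa=(1-e^{\varepsilon_1})(1-e^{\varepsilon_2})$ and $I_\lambda=1-\kappa\sum_{c'\in\lambda}e^{c'}$. Then $Y_\lambda(z)$ is the product of the factors $z-\omega$ over the weights $\omega$ of the virtual character $I_\lambda$, with their multiplicities. The character of the tangent space is $T_\lambda=(1-I_\lambda I_\lambda^*)/\kappa$. Since $I_\mu=I_\lambda-\kappa e^c$, we have
$$T_\mu-T_\lambda=(e^cI_\lambda^*-1)+(e^{-c-\varepsilon}I_\mu+1).$$
The first bracket has Euler class $Y'_\lambda(c)$. The second has rank $2$, so its Euler class equals that of its dual, which is the residue in (\ref{eqratio}).
\end{proof}

\begin{lemm}\label{lereg} The coefficients of $\Phi$ with respect to $q$ are power series in $\varepsilon$ and $\eta$. The $k$-th cumulant of $\log (Y(z)/z)$ with respect to $\langle\;\rangle$ is a power series in $q,\varepsilon,\eta$ which is divisible by $\eta^{k-1}$.
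\end{lemm}
\begin{proof} Regard the Taylor coefficients of $g$ as variables, and suppose that the first assertion holds modulo $q^n$. The joint cumulants of the power sums $\sum_{c\in\lambda}c^i$ are the partial derivatives of $\log Z=\Phi/\eta$ with respect to these variables. By (\ref{eqY}), $\log(Y(z)/z)$ is $\eta$ times a linear combination of power sums, with coefficients that are power series in $\varepsilon,\eta$. So the second assertion holds modulo $q^n$. Consequently $\langle Y(z)^{-1}\rangle$ is a power series in $\varepsilon,\eta$ modulo $q^n$.

Now $Y_\lambda(z+\varepsilon)=z+\varepsilon+\eta|\lambda|/z+O(z^{-2})$. Integrating the series of Lemma \ref{leloop} over $\Gamma$ gives
$$q\,\partial_q\Phi=q\oint e^{g(z)}\langle Y(z)^{-1}\rangle\,dz .$$
Hence the first assertion holds modulo $q^{n+1}$, and we conclude by induction.
\end{proof}

We may thus write, modulo terms of degree at least $3$,
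$$\Phi=\Phi_0+\varepsilon\Phi_1+\varepsilon^2\Phi_2+\eta\Phi_3 .$$
Denote by $\partial_\xi$ the derivative at $\xi=0$ along the family of functions $g(z+\xi)$. On a toric surface, the localization formula expresses the equivariant version of $G$ as a product of one series $Z$ for each fixed point of $S$. In each factor, $g$ is translated by the weight $\xi$ of $H$ at the fixed point, and $\varepsilon$ and $\eta$ are the restrictions of $K_S$ and $c_2(S)$. Take logarithms, apply the localization formula on $S$ to the sum of the terms $\Phi/\eta$, and set the equivariant parameters to zero. We obtain
\begin{equation}\label{eqlogG}
\log G=\tfrac12\,\partial_\xi^2\Phi_0\;H^2+\partial_\xi\Phi_1\;H\cdot K_S+\Phi_2\,K_S^2+\Phi_3\,c_2(S).
\end{equation}
By universality, (\ref{eqlogG}) holds for every pair $(S,H)$.

We now put Lemma \ref{leloop} in the form that we will solve. A dot denotes $q\partial_q$ and a prime denotes $\partial_z$. Modulo degree $3$, let $\eta\, b(z)$ be the variance of $\log (Y(z)/z)$, and let
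$$\Lambda=\Big(1+\frac{\varepsilon^2}8\partial_z^2\Big)\big\langle\log Y(z+\varepsilon/2)\big\rangle=\Lambda_0+\varepsilon\Lambda_1+\varepsilon^2\Lambda_2+\eta\Lambda_3 .$$
The coefficients of $\Lambda-\log z$ are polynomials in $1/z$, and (\ref{eqY}) gives
\begin{equation}\label{eqinfty}
\Lambda=\log z+\frac{\varepsilon}{2z}+\frac{\dot\Phi-\varepsilon^2/4}{z^2}+O(z^{-3}).
\end{equation}
By Lemma \ref{lereg}, cumulants of order at least $3$ do not contribute modulo degree $3$. Lemma \ref{leloop} therefore says that
\begin{equation}\label{eqloop}
\exp\Big(\frac{\varepsilon\Lambda'+\eta b}2\Big)\,\big(e^{\Lambda}-q\,e^{g-\Lambda}\big)\quad\hbox{is regular modulo degree }3 .
\end{equation}
Finally, suppose that $g$ varies in the direction $\delta g=U'$. Then $\delta\Phi=\eta\langle\sum_cU'(c)\rangle$. Modulo degree $2$ we have $\Lambda=\log z+\varepsilon/(2z)+\eta\langle\sum_c(z-c)^{-2}\rangle$, so that
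\begin{equation}\label{eqvar}
\delta\Phi_0=\oint U\,(\Lambda_0-\log z)\,dz,\qquad \delta\Phi_1=\oint U\Big(\Lambda_1-\frac1{2z}\Big)dz .
\end{equation}

\section{The four universal series\label{secsolve}}
We use the change of variable
$$z=v+\gamma(t+t^{-1}),\qquad t=e^\theta,\qquad \sigma:=\frac{dz}{d\theta}=2\gamma\sinh\theta .$$
For $v$ and $\gamma\neq0$ small, the preimage of the disc is an annulus in the $t$-plane. We identify $\Gamma$ with its outer boundary. A holomorphic function $U$ on the disc is the same thing as a holomorphic function $\sum_k U_kt^k$ on the annulus with $U_k=U_{-k}$. We write $U_-=\sum_{k\geq1}U_kt^{-k}$. A bar denotes the substitution $t\mapsto1/t$, and the words even and odd refer to this substitution.

Both $g_0$ and $g_1/\gamma$ are holomorphic functions of $v$ and $\gamma^2$. Hence the equations
\begin{equation}\label{eqend}
\gamma^2=-q\,e^{g_0},\qquad v=\gamma g_1
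\end{equation}
define $v$ and $\gamma^2$ as holomorphic functions of $q$ vanishing at $q=0$. We fix this choice. Near $\Gamma$, the functions $\gamma t$ and $\sigma$ are then holomorphic in $(z,q)$ and reduce to $z$ at $q=0$. Put
\begin{equation}\label{eqp}
p=\theta-\sum_{k\geq1}g_k\sinh k\theta,\qquad \mu=\log\frac{\sinh p}{\sinh\theta}=\sum_{k\in\mathbb{Z}}\mu_kt^k,\qquad
D_\pm=1-\sum_{k\geq1}(\pm1)^kkg_k .
\end{equation}
Thus $D_\pm$ is the value of $e^\mu$ at $t=\pm1$. We will see below that $\mu$ is holomorphic on the disc for $q$ small. From now on, sums over $k$ run over $k\geq1$.

\begin{prop}\label{proseries} If $g(0)=0$, then
\begin{align*}
\log G={}&-g_0\,\chi(H)+\mu_0\,(H\cdot K_S-K_S^2)+\frac12\Big(\sum kg_k^2-\log D_+D_-\Big)\chi(\cO_S)\\
&+\Big(\frac14\log D_+D_--\frac12\sum k\mu_k^2-\frac18\sum kg_k^2\Big)K_S^2 .
\end{align*}
\end{prop}

The proof consists in computing the four terms of (\ref{eqlogG}). We first solve (\ref{eqloop}) in degrees $0$ and $1$.

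\begin{lemm}\label{lezero} One has $\Lambda_0=\log(\gamma t)+g_-$. If $\delta g=U'$, then $\delta\Lambda_0=(U_-)'$ at fixed $z$. Moreover $b=-\gamma^2/\sigma^4$.
\end{lemm}
\begin{proof} The series $\Lambda_0=\log z+O(z^{-2})$ is determined, order by order in $q$, by the regularity of $e^{\Lambda_0}-qe^{g-\Lambda_0}$. Let $y=\gamma t\,e^{g_-}$. By (\ref{eqend}), we have $\log y=\log z+O(z^{-2})$ and $y\bar y=-qe^g$. The function $y+\bar y$ is even, hence holomorphic on the disc. So $\Lambda_0=\log y$.

The function $(y-\bar y)/\sigma$ is also holomorphic on the disc, and it tends to $1$ on $\Gamma$ as $q\rightarrow0$. By the maximum principle it is invertible on the disc for $q$ small. Since $y/\bar y=e^{2p}$, it equals $e^{(g-g_0)/2}\sinh p/\sinh\theta$. This shows that $\mu$ is holomorphic on the disc.

The variation $\delta\Lambda_0$ is $O(z^{-2})$, and $y\,\delta\Lambda_0+\bar y\,(\delta g-\delta\Lambda_0)$ is regular. These two properties characterize it. Indeed, if $u$ is the difference of two solutions, then $\sigma u$ is regular and $O(z^{-1})$, hence zero. Now take $u=(U_-)'$. We have $u=O(z^{-2})$ and $u+\bar u=\delta g$. The function $yu+\bar y\bar u$ is even with at most simple poles at $t=\pm1$, so it has no poles. Thus $\delta\Lambda_0=u$.

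By (\ref{eqY}), the covariance of $\log Y(z)$ and $\log Y(\zeta)$ is $\eta\,\delta\Lambda_0(z)$ modulo degree $3$, where $\delta g=(\zeta-z)^{-2}$. Take $\zeta$ outside the disc, and let $t_\zeta,\sigma_\zeta$ be the values of $t,\sigma$ at $\zeta$. For $U=(\zeta-z)^{-1}$ we find
$$U_-=\frac1{\sigma_\zeta(tt_\zeta-1)},\qquad (U_-)'=-\frac{tt_\zeta}{\sigma\sigma_\zeta(tt_\zeta-1)^2}.$$
Each coefficient in $q$ of the last expression is a polynomial in $1/z$ and $1/\zeta$. We may therefore put $\zeta=z$, which gives $b$.
\end{proof}

Multiply (\ref{eqloop}) by the regular series $e^{-\varepsilon g'/4}\,\sigma/(y-\bar y)$. Since $\Lambda_0'=p'+g'/2$, we find that
$$\sigma\exp\Big(\frac{\varepsilon p'+\varepsilon^2\Lambda_1'+\eta b}2\Big)\big(\coth p\,\cosh(\Lambda-\Lambda_0)+\sinh(\Lambda-\Lambda_0)\big)$$
is regular modulo degree $3$. Its coefficients of $\varepsilon$, $\varepsilon^2$ and $\eta$ are the regular series
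\begin{align}
&\sigma\big(\Lambda_1+\tfrac12p'\coth p\big),\label{eqone}\\
&\sigma\big(\Lambda_2+\tfrac12p'\Lambda_1+\tfrac12(\Lambda_1^2+\Lambda_1'+\tfrac14p'^2)\coth p\big),\label{eqtwo}\\
&\sigma\big(\Lambda_3+\tfrac12b\coth p\big).\label{eqthree}
\end{align}
A subscript $\theta$ will denote $\partial_\theta$. Introduce
$$\ell=p_\theta\coth p=\coth\theta+\mu_\theta,\qquad h=1+\sum k\mu_k\cosh k\theta,$$
$$a=h-\tfrac12\ell=1-\tfrac12\coth\theta-(\mu_-)_\theta .$$
The function $\ell$ is odd, and $h$ is even and holomorphic on the annulus. The function $a$ is holomorphic for $|t|>1$ and takes the value $1/2$ at infinity. So $a/\sigma=1/(2z)+O(z^{-2})$, and substituting $a/\sigma$ for $\Lambda_1$ in (\ref{eqone}) gives the regular series $h$. By the uniqueness argument in the proof of Lemma \ref{lezero},
\begin{equation}\label{eqLone}
\Lambda_1=a/\sigma .
\end{equation}

\begin{lemm}\label{lefirst} One has
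\begin{equation}\label{eqgmu}
\sum kg_k\mu_k=\mu_0+\sum g_{2k}.
\end{equation}
If $g(0)=0$, then $\partial_\xi^2\Phi_0=-g_0$ and $\partial_\xi\Phi_1=\mu_0+g_0/2$.
\end{lemm}
\begin{proof} For $q$ small, $|e^{-2p}|<1$ on the circle $|t|=2$. Expanding the logarithm, we get $\oint\log(1-e^{-2p})\,dp=0$. On the other hand,
$$\log(1-e^{-2p})=\log(1-t^{-2})+\mu+(\theta-p),\qquad dp=\Big(1-\sum kg_k\cosh k\theta\Big)d\theta .$$
The three summands contribute $\sum g_{2k}$, $\mu_0-\sum kg_k\mu_k$ and $0$ respectively. This proves (\ref{eqgmu}).

For $\delta=\partial_\xi$ we can take $U=g$ in (\ref{eqvar}). Differentiate the first formula of (\ref{eqvar}) once more, use Lemma \ref{lezero}, and integrate by parts:
$$\partial_\xi^2\Phi_0=\oint g'(\Lambda_0-\log z)\,dz+\oint g\,dg_-=\oint g\,\Big(\frac{dz}z-d\theta\Big)=-g_0 .$$
The second formula of (\ref{eqvar}), together with (\ref{eqLone}), gives
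$$\partial_\xi\Phi_1=\oint g\,a\,d\theta=\frac{g_0}2-\sum g_{2k}+\sum kg_k\mu_k ,$$
and we conclude by (\ref{eqgmu}).
\end{proof}

For the two remaining series we need the dependence on $q$ at fixed $t$. In what follows, dots are taken at fixed $t$. Put
$$w=\frac{\dot\gamma}\gamma,\qquad X=\frac{\dot z}\sigma=\frac{\dot v/(2\gamma)+w\cosh\theta}{\sinh\theta},\qquad J=\sum kg_k^2-g_0 .$$
Near $t=\pm1$ we use the coordinate $\vartheta=\log(\pm t)$. Modulo $\pi i$, we write $p=D\vartheta+E\vartheta^3+O(\vartheta^5)$, where $D=D_\pm$. The symbol $\sum_\pm$ denotes summation over these two points.

\begin{lemm}\label{leflow} One has
\begin{equation}\label{eqmudot}
\dot\mu=\ell X-\tfrac12\coth p\,\coth\theta,\qquad X=\frac1{2D\vartheta}+\Big(\frac w2-\frac1{12D}\Big)\vartheta+O(\vartheta^3),
\end{equation}
and
\begin{equation}\label{eqsums}
\sum_\pm\frac1D=4w=2(\dot g_0+1),\qquad \sum_\pm\frac E{D^2}=\frac23\,q\partial_q\log D_+D_-,\qquad \sum_\pm D=2(\dot J+1).
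\end{equation}
\end{lemm}
\begin{proof} The derivation $q\partial_q$ is the variation with $\delta g=1$, for which $U_-=\gamma/t$. We have $p=\Lambda_0-\frac12\log(-qe^g)$. By Lemma \ref{lezero}, the derivative of $p$ at fixed $z$ is therefore $(\gamma/t)'-\frac12=-\frac12\coth\theta$. At fixed $t$ this becomes
$$\dot p=p_\theta X-\tfrac12\coth\theta .$$
Multiplying by $\coth p$ gives the formula for $\dot\mu$. Since $\dot p$ has no pole at $t=\pm1$, the residue $w\pm\dot v/(2\gamma)$ of $X$ equals $1/(2D_\pm)$. This gives the expansion of $X$ and the equality $\sum_\pm1/D=4w$. The relation $2w=\dot g_0+1$ follows from (\ref{eqend}).

The coefficient of $\vartheta$ in $\dot p$ is $\dot D=3E/(2D)+Dw/2-1/4$. Dividing by $D$ and summing over the two points gives the second formula of (\ref{eqsums}).

Finally, integration by parts gives $\oint g'(\Lambda_0-\log z)\,dz=g(0)+J$. Differentiating the left-hand side at fixed $z$, we obtain
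$$\dot J=\oint g'\,d(\gamma/t)=-\sum_{k\ {\rm even}}kg_k=\tfrac12(D_++D_-)-1.\qedhere$$
\end{proof}

\begin{lemm}\label{lesecond} If $g(0)=0$, then
\begin{align*}
\Phi_3&=\tfrac1{24}\big(J-g_0-\log D_+D_-\big),\\
\Phi_2&=-\mu_0-\tfrac12\sum k\mu_k^2+\tfrac5{24}\log D_+D_--\tfrac1{12}J-\tfrac16g_0 .
\end{align*}
\end{lemm}
\begin{proof} All terms vanish at $q=0$, so it suffices to compare derivatives. We use the following remark. If $\Omega$ is odd and holomorphic on the annulus away from $t=\pm1$, then $\oint\Omega\,d\theta=\frac12\sum_\pm\Res\Omega\,d\theta$. We also need the expansion
$$\coth p=\frac1{D\vartheta}+\Big(\frac D3-\frac E{D^2}\Big)\vartheta+O(\vartheta^3).$$

By (\ref{eqinfty}), $\dot\Phi_3=\oint\sigma\Lambda_3\,dz$. The integral of the regular series (\ref{eqthree}) is zero, so
$$\dot\Phi_3=\frac18\oint\frac{\coth p}{\sinh^2\theta}\,d\theta=\frac1{16}\sum_\pm\Big(\frac D3-\frac E{D^2}-\frac1{3D}\Big).$$
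The formula for $\Phi_3$ now follows from (\ref{eqsums}).

In the same way, (\ref{eqinfty}), (\ref{eqtwo}) and (\ref{eqLone}) give
$$\dot\Phi_2-\frac14=-\frac12\oint\Big(p_\theta a+\big(a^2+a_\theta-a\coth\theta+\tfrac14p_\theta^2\big)\coth p\Big)d\theta .$$
Substitute $a=h-\ell/2$. Since $p_\theta-\ell\coth p=(\coth p)_\theta$, the even part of the integrand is $(h\coth p)_\theta-h\coth p\,\coth\theta$. The odd part is
$$\Omega=-\tfrac12p_\theta\ell+\big(h^2+\tfrac14\ell^2-\tfrac12\ell_\theta+\tfrac12\ell\coth\theta+\tfrac14p_\theta^2\big)\coth p .$$
By (\ref{eqmudot}), it follows that
\begin{equation}\label{eqPhitwo}
\dot\Phi_2-\frac14=-\oint h\dot\mu\,d\theta+\oint h\ell X\,d\theta-\frac14\sum_\pm\Res\Omega\,d\theta .
\end{equation}
We compute the three terms. First,
$$\oint h\dot\mu\,d\theta=\dot\mu_0+\sum k\mu_k\dot\mu_k .$$
Near $t=\pm1$, write $\ell=1/\vartheta+2\nu\vartheta+O(\vartheta^3)$, and let $h_\pm$ be the value of $h$. We have $h\ell=(\bar a^2-a^2)/2$. The function $a^2X$ is holomorphic for $|t|>1$, with value $w/4$ at infinity. The function $\bar a^2X$ is holomorphic inside $\Gamma$ except at $t=\pm1$, with value $-w/4$ at $t=0$. As $\bar a=1/(2\vartheta)+h_\pm+\nu\vartheta+O(\vartheta^2)$, we get
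$$\oint h\ell X\,d\theta=-\frac w4+\sum_\pm\Big(\frac{h_\pm^2+\nu}{4D}+\frac w{16}-\frac1{96D}\Big).$$
The factor of $\coth p$ in $\Omega$ is $5/(4\vartheta^2)+h_\pm^2+\nu+1/6+D^2/4+O(\vartheta^2)$, whence
$$\Res\Omega\,d\theta=\frac{h_\pm^2+\nu+1/6}D+\frac D6-\frac{5E}{4D^2}.$$
The terms $h_\pm^2+\nu$ cancel in (\ref{eqPhitwo}). Using $\sum_\pm1/D=4w$, we are left with
$$\dot\Phi_2=\frac14-\dot\mu_0-\sum k\mu_k\dot\mu_k+\sum_\pm\Big(\frac{5E}{16D^2}-\frac D{24}\Big)-\frac w3 .$$
By (\ref{eqsums}), this is the derivative of the stated expression.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proseries}] Insert Lemmas \ref{lefirst} and \ref{lesecond} in (\ref{eqlogG}), and use the formulas $c_2(S)=12\chi(\cO_S)-K_S^2$ and $\chi(H)=\frac12(H^2-H\cdot K_S)+\chi(\cO_S)$.
\end{proof}

\section{Proof of Theorems \ref{theomain} and \ref{theoschur}\label{secproof}}
We first obtain the generating series of the Schur numbers with at most $j$ rows.

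\begin{prop}\label{progen} Put $u_i=\alpha_i/(P_i\sqrt P)$ for $1\leq i\leq j$. Then
$$\sum_{n\geq0}(-1)^n\sum_{|\lambda|=2n}s_\lambda(u_1,\ldots,u_j)\int_{S^{[n]}}s_\lambda(H^{[n]})
=P^{-\chi(H)}A^{-\chi(\cO_S)}B^{\,H\cdot K_S-K_S^2}\,C^{\,K_S^2}.$$
\end{prop}
\begin{proof} Take $g(z)=-\sum_i\log(1-a_iz)$. By the Cauchy identity,
$$G=\sum_nq^n\sum_{|\lambda|=2n}s_\lambda(a_1,\ldots,a_j)\int_{S^{[n]}}s_\lambda(H^{[n]}).$$
Let $\gamma$ be small, let the ratios $\alpha_i/\gamma$ be bounded, and set
$$a_i=\frac{\alpha_i}{\gamma P_i},\qquad q=-\frac{\gamma^2}P,\qquad v=\gamma e_1 .$$
Then $G$ becomes the left-hand side of the proposition. Moreover
$$1-a_iz=\frac{(1-\alpha_it)(1-\alpha_i/t)}{P_i}.$$
Hence $g_0=\log P$ and $g_k=\frac1k\sum_i\alpha_i^k$, so the equations (\ref{eqend}) are satisfied. From (\ref{eqp}) we get
$$2\sinh p=\frac{t\prod_i(1-\alpha_it)-t^{-1}\prod_i(1-\alpha_i/t)}{\prod_i\sqrt{(1-\alpha_it)(1-\alpha_i/t)}}=(t-t^{-1})\,F(t)\,e^{(g-g_0)/2}.$$
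Thus $\mu_0=f_0$ and $\mu_k=f_k+g_k/2$ for $k\geq1$, and
\begin{equation}\label{eqDD}
D_+D_-=\frac{F(1)F(-1)}{\prod_i(1-\alpha_i^2)}=\exp\Big(2f_0+4\sum f_{2k}+2\sum g_{2k}\Big).
\end{equation}
Since $\sum kg_k^2=-\sum_{i,l}\log(1-\alpha_i\alpha_l)$, the coefficient of $\chi(\cO_S)$ in Proposition \ref{proseries} is $-\log A$. By (\ref{eqgmu}),
$$\frac12\sum k\mu_k^2+\frac18\sum kg_k^2=\frac12\sum kf_k^2+\frac12\sum kg_k\mu_k=\frac12\Big(\sum kf_k^2+f_0+\sum g_{2k}\Big).$$
Together with (\ref{eqDD}), this shows that the last bracket in Proposition \ref{proseries} is $\log C$. Expanding in powers of $\gamma$, with the ratios $\alpha_i/\gamma$ fixed, gives the required identity of formal series in the $\alpha_i$.
\end{proof}

To extract coefficients we use the Lagrange--Good formula \cite{good}. Since each $u_i/\alpha_i$ is an invertible power series, the constant term of a Laurent series in $u$ equals the constant term in $\alpha$ of the same series multiplied by $\det(\partial\log u_i/\partial\log\alpha_l)$. This determinant is given by the following lemma, which we prove after the theorems.

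\begin{lemm}\label{lejac} One has $\det(\partial\log u_i/\partial\log\alpha_l)=F(1)F(-1)/P$.
\end{lemm}

\begin{proof}[Proof of Theorem \ref{theomain}] Since $P_i/\alpha_i=\alpha_i+\alpha_i^{-1}+e_1$, we have
\begin{equation}\label{eqvand}
u_i-u_l=\frac{(\alpha_i-\alpha_l)(1-\alpha_i\alpha_l)}{P_iP_l\sqrt P}.
\end{equation}
The coefficient of $s_{(m^j)}(u)=(u_1\cdots u_j)^m$ in a symmetric series is the constant term of its product with
$$\frac1{j!}\prod_iu_i^{-m}\prod_{i\neq l}\Big(1-\frac{u_i}{u_l}\Big).$$
By (\ref{eqvand}) and the equality $jm=2n$, this expression equals
$$P^{\,m+n-j+1}\,\Theta^2\cdot\frac1{j!}\prod_i\alpha_i^{-m}\prod_{i\neq l}\Big(1-\frac{\alpha_i}{\alpha_l}\Big).$$
Multiplying $P^{m+n-j+1}\Theta^2$ by the determinant of Lemma \ref{lejac} gives $P^{r+1}A^2$. The theorem now follows from Proposition \ref{progen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoschur}] The coefficient of $s_\lambda(u)$ in a symmetric series is the constant term of its product with
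$$\prod_iu_i^{-(\lambda_i+j-i)}\prod_{i<l}(u_i-u_l)=\Theta\prod_iP_i^{\,\lambda_i-i+n+1}\cdot\prod_i\alpha_i^{-(\lambda_i+j-i)}\prod_{i<l}(\alpha_i-\alpha_l).$$
We conclude as before, using $\Theta F(1)F(-1)=A^2/\Theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lejac}] Put $\beta_i=P_i/\alpha_i$ and $\delta_i=\alpha_i-\alpha_i^{-1}$, and let $\mathbf 1$ be the column vector with all entries $1$. We have
$$\log u_i=-\log\beta_i-\tfrac12\sum_l(\log\beta_l+\log\alpha_l),\qquad
\Big(\frac{\partial\beta_i}{\partial\log\alpha_l}\Big)={\rm diag}(\delta)+\mathbf 1\alpha^T .$$
The matrix in the lemma is therefore
$$-\Big({\rm Id}+\tfrac12\mathbf 1\mathbf 1^T\Big)\,{\rm diag}(\beta)^{-1}\Big({\rm diag}(\delta)+\mathbf 1\alpha^T+\frac{\beta\mathbf 1^T}{j+2}\Big).$$
The first bracket has determinant $(j+2)/2$. The last one is a perturbation of rank two of a diagonal matrix. With $\tau_k=\sum_i\alpha_i^k/(1-\alpha_i^2)$, the determinant is thus
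$$\frac{\prod_i(1-\alpha_i^2)}{2P}\,
\det\begin{pmatrix}1-\tau_2&-2\tau_1+e_1(1-\tau_2)\\-\tau_1&2(1-\tau_2)-e_1\tau_1\end{pmatrix}
=\frac{\prod_i(1-\alpha_i^2)}{P}\,\big((1-\tau_2)^2-\tau_1^2\big).$$
Since $D_\pm=1-\tau_2\mp\tau_1$, the lemma follows from (\ref{eqDD}).
\end{proof}

\section{Enumerativity and examples\label{secex}}
For a general projection of a sufficiently positive embedding, $N_{n,j}$ is an actual number of planes.

\begin{prop} Assume (\ref{eqdim}) and $j<n$. Suppose that $H^0(S,H)$ generates $H^{[n+1]}$, and let $W\subset H^0(S,H)$ be a general subspace of dimension $r+1$. Then $W$ defines a morphism $S\rightarrow\mathbf P^r$, and exactly $N_{n,j}(S,H)$ planes of dimension $n-j-1$ have a preimage containing a subscheme of length $n$. Each of these preimages consists of $n$ reduced points.
\end{prop}
\begin{proof} As $j<n$, we have $m\geq3$ and $r\geq3$, so $W$ has no base points. The scheme $V_{n,j}(W)$ is the inverse image of a general translate of a Schubert variety, under the morphism from $S^{[n]}$ to the Grassmannian of quotients of rank $n$ of $H^0(S,H)$. By Kleiman's transversality theorem, it is finite and reduced, it parametrizes reduced subschemes, and $V_{n,j+1}(W)$ is empty. For the same reason $V_{n+1,j+1}(W)$ is empty, since its expected codimension is $(j+1)m>2n+2$. Each point of $V_{n,j}(W)$ thus spans an $(n-j-1)$-plane and is the whole preimage of that plane.
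\end{proof}

\begin{proof}[Proof of Corollary \ref{corotriv}] For a $K3$ surface, (\ref{eqmain}) is $P^{r-g}$. If $r\geq g$, this is a polynomial of degree $2j(r-g)$, whereas $s_{(m^j)}$ has degree $jm$. This proves (i).

In case (ii), (\ref{eqmain}) is the polynomial $A^2=\Theta^2F(1)F(-1)$. It has degree $2j^2$, and its homogeneous part of that degree is $(-1)^j(j+1)^2e_j^{2j}$. This gives the values of $N_{n,j}$. For $n=j^2$ we have $r+1=j(j+1)$, and $V_{n,j}(H^0(S,H))$ is nonempty because its Porteous class is nonzero.
\end{proof}

\begin{rema}{\rm For $j=1$ we have $\alpha=\rho/(1+\rho^2)$. The substitution $\rho^2=-x/(1-x)$ gives
$$P=\frac{1-6x+6x^2}{(1-2x)^2},\qquad A=\frac1{1-2x},\qquad B=\frac{1-x}{1-2x},\qquad C=\frac1{1-x},$$
and $-u^2=x(1-x)(1-2x)^4/(1-6x+6x^2)^3$. Proposition \ref{progen} then becomes Lehn's formula in its original form \cite[Conjecture 4.9]{lehn}.}
\end{rema}

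\begin{rema}{\rm For $j=2$, Theorem \ref{theomain} counts the $n$-secant $(n-3)$-planes to a surface in $\mathbf P^{2n-3}$. The following Schur coefficients are needed for $n=3$; the coefficients of $s_{(1,1)}$ all vanish.
$$\begin{array}{c|cccc}
&\log P&\log A&\log B&\log C\\ \hline
s_{(2)}&2&-2&-1&-1\\
s_{(3,1)}&0&0&-1/2&-1/2\\
s_{(3,3)}&-4/3&-8/3&-4/3&-7/3
\end{array}$$
With $d=H^2$, they give
$$6N_{3,2}=d^3-12d^2+44d-(3d-24)\,H\cdot K_S+4K_S^2-2c_2(S),$$
which is the classical formula for the triple points of a projection to $\mathbf P^3$.

For a $K3$ surface of genus $g$ one only needs $P=1+2s_{(2)}+2s_{(3,1)}+3s_{(2,2)}$. For instance, the numbers of quadrisecant lines in $\mathbf P^5$ and of six-secant $3$-planes in $\mathbf P^9$ are
\begin{align*}
N_{4,2}&=48\binom{5-g}4+60\binom{5-g}3+13\binom{5-g}2,\\
N_{6,2}&=960\binom{9-g}6+1680\binom{9-g}5+792\binom{9-g}4+71\binom{9-g}3 .
\end{align*}}
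\end{rema}

\end{document}
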